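\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Af}{\mathfrak{A}}
\newcommand{\Aloc}{\mathfrak{A}_{\mathrm{loc}}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Bs}{\mathcal{B}_{\mathrm{s}}}
\newcommand{\Bsd}{\mathcal{B}_{\mathrm{sd}}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Dynamics for summable quantum spin interactions]
{The existence problem for the dynamics of quantum spin systems with
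summable interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{quantum spin systems, small space of interactions, unbounded
derivations, thermodynamic limit, many-body interactions, Carleman condition}

\begin{document}

\begin{abstract}
An absolutely summable interaction of a quantum spin system defines a
derivation on the local observables. We prove that it need not define a time
evolution, even if it is translation invariant and acts on the spin-$1/2$ chain.
In our examples the derivation has no extension which generates a
$C^*$-dynamics, and the finite-volume evolutions diverge at every positive time.
We also determine exactly for which weights $f$ the condition
$\sum_{X\ni0}f(|X|)\norm{\Phi(X)}<\infty$ guarantees a dynamics. Among powers,
the critical weight is $f(n)=n$. On a finer scale it is
$n/(\log n\,(\log\log n)^2)$, and it becomes $n/(\log n\,\log\log n)$ when
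translation invariance is dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The equilibrium theory of quantum spin systems is usually developed for
translation invariant interactions which are absolutely summable. They form the
so-called small space, e.g., \cite{BR2,Is,Ru,Si}. Such an interaction provides
an equation of motion for every local observable. In order to speak of KMS
states, of constants of motion, or of approach to equilibrium, one has to know
that this equation can be integrated. This is the $C^*$-algebraic counterpart of
the problem of essential self-adjointness.

Let us fix the setting, following \cite[Section 6.2]{BR2}. Let $\Gamma$ be a
countably infinite set of \emph{sites} and $\hf$ a Hilbert space of finite
dimension at least $2$. For a finite set $X\subset\Gamma$, we denote by $\Af_X$
the algebra of operators on $\hf^{\otimes X}$. The union $\Aloc$ of these
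algebras consists of the \emph{local observables}, and its norm completion is
$\Af$. An \emph{interaction} $\Phi$ assigns a self-adjoint $\Phi(X)\in\Af_X$ to
every nonempty finite $X$. By a \emph{weight} we mean a function
$f\colon\{1,2,\dotsc\}\to(0,\infty)$ such that $f(n)$ is nondecreasing and
$f(n)/n$ is nonincreasing. We set
\[
  \norm\Phi_f:=\sup_{x\in\Gamma}\sum_{X\ni x}f(|X|)\,\norm{\Phi(X)}.
\]
We say that $\Phi$ is \emph{summable} if this is finite for $f=1$. In this case
\[
  \delta_\Phi(A):=\rmi\sum_X[\Phi(X),A],\quad\text{with }A\in\Aloc,
\]
is a closable derivation. The evolution in a finite volume $\Lambda$ is
\[
  \tau^t_\Lambda(A):=e^{\rmi tH_\Lambda}Ae^{-\rmi tH_\Lambda},
  \quad\text{where }H_\Lambda:=\sum_{X\subset\Lambda}\Phi(X).
\]
A \emph{$C^*$-dynamics} is a strongly continuous one-parameter group of
$*$-automorphisms of $\Af$. We call $\Phi$ \emph{complete} if the closure of
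$\delta_\Phi$ generates a $C^*$-dynamics. The latter is then the strong limit of
$\tau_\Lambda^t$, see Proposition~\ref{p:gen}. At the opposite extreme, we call
$\Phi$ \emph{explosive} if both of the following hold:
\begin{enumerate}
\item[(E1)] There is no $C^*$-dynamics whose generator extends $\delta_\Phi$.
\item[(E2)] For every $t>0$ there is $A\in\Aloc$ such that
  $(\tau^t_{\Lambda_n}(A))_n$ does not converge in norm, whichever increasing
  sequence $(\Lambda_n)_n$ of finite sets exhausting $\Gamma$ is chosen.
\end{enumerate}
When $\Gamma=\Z^d$, we write $\Bc_f$ for the real Banach space of translation
invariant interactions with $\norm\Phi_f<\infty$. The choice $f=1$ gives the
\emph{small space} $\Bs$. As in \cite{JPS1,JPS2}, the set of complete elements
of $\Bs$ is denoted by $\Bsd$.

Sufficient conditions for completeness have a long history. The theorem of
Robinson and Ruelle \cite{Ro,Ru}, see \cite[Theorem 6.2.4]{BR2}, asks that
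$\sum_{X\ni0}e^{r|X|}\norm{\Phi(X)}<\infty$ for some $r>0$. Lieb--Robinson
bounds \cite{LR} allow one to trade this for decay in the diameter
\cite{NOS,BP,NSY}. For instance, it is enough that
$\sum_{X\ni0}|X|(1+\operatorname{diam}X)^\gamma\norm{\Phi(X)}<\infty$ for some
$\gamma>d$, see \cite[Section 2.1]{JPS2}. A third approach controls the sum of
the single-site oscillations of an observable. It is due to Liggett
\cite[Chapter I]{Li} for classical systems and was carried over to quantum
systems in \cite{Ma}, see also \cite{BDPP}. Its natural range is the first
moment condition, i.e., the weight $f(n)=n$, and we do not regard this case as
new. We mention also the recent existence results \cite{RWW}, for irreversible
dynamics, and \cite{TWW}, for terms which grow in space.

For the whole small space, no existence theorem is available. Thus the existence
of a dynamics is a hypothesis in the equivalence between the KMS condition and
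the variational principle \cite{AM}, and the theory of approach to equilibrium
of \cite{JPS1,JPS2,Sz} is built on the implicitly defined class $\Bsd$. To our
knowledge, it has not been decided in the literature whether $\Bsd=\Bs$, nor
which decay in $|X|$ is really needed. We answer both questions.

We begin with a criterion which allows the first moment to be infinite.

\begin{proposition}\label{p:carleman}
Let $\Phi\ne0$ be a summable interaction on $\Gamma$ and set
\[
  m(N):=\sup_{x\in\Gamma}\sum_{X\ni x}\min(|X|,N)\,\norm{\Phi(X)}.
\]
Then $\Phi$ is complete, provided that
\begin{equation}\label{e:carleman}
  \sum_{N\ge1}\frac1{N\,m(N)}=\infty.
\end{equation}
\end{proposition}

The proof is in Section~\ref{s:carleman}. No geometry of $\Gamma$ enters.
Condition \eqref{e:carleman} is of the same type as Carleman's condition for
Jacobi matrices \cite[Chapter VII]{Be} and as the non-explosion criterion for
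Markov branching processes \cite[Chapter V]{Ha}. Informally, $1/m(N)$ is the
time that an observable needs in order to spread from $N$ to $2N$ sites.

In terms of weights, nothing better can be proved. In Section~\ref{s:general} we
obtain:

\begin{theorem}\label{t:general}
Let $f$ be a weight.
\begin{enumerate}
\item If $\sum_nf(n)/n^2=\infty$, every interaction on $\Gamma$ with
  $\norm\Phi_f<\infty$ is complete.
\item If $\sum_nf(n)/n^2<\infty$, there is an explosive interaction on $\Gamma$
  with $\norm\Phi_f<\infty$.
\end{enumerate}
\end{theorem}

We turn to the translation invariant case, which is our main concern. Here a
term which is needed at one place must be paid for at every site, and the
threshold is a different one. For $\lambda>0$, set
\[
  \kappa_f(\lambda):=\inf_{n\ge1}
  \Bigl(\frac{\log n}\lambda+\lambda\,\frac{f(n)}n\Bigr).
\]

\begin{theorem}\label{t:main}
Let $\Gamma=\Z^d$, with $d\ge1$, and let $f$ be a weight.
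\begin{enumerate}
\item If $\sum_{r\ge1}\kappa_f(2^r)=\infty$, every $\Phi\in\Bc_f$ is complete.
\item If $\sum_{r\ge1}\kappa_f(2^r)<\infty$, there is an explosive
  $\Phi\in\Bc_f$.
\end{enumerate}
\end{theorem}

We stress that both theorems hold for every $\hf$, and that all interactions are
independent of time. We single out some consequences.

\begin{corollary}\label{c:main}
Let $\Gamma=\Z^d$.
\begin{enumerate}
\item For every $\alpha\in[0,1)$ there is an explosive translation invariant
  $\Phi$ with $\sum_{X\ni0}|X|^\alpha\norm{\Phi(X)}<\infty$. In particular,
  $\Bsd\ne\Bs$.
\item Let $p\ge0$ and let $f$ be a weight with
  $f(n)\asymp n/(\log n\,(\log\log n)^p)$ for large $n$. Then
  $\Bc_f\subset\Bsd$ if and only if $p\le2$. Without translation invariance,
  $\norm\Phi_f<\infty$ implies completeness if and only if $p\le1$.
\item The set $\Bsd$ is a dense $G_\delta$ subset of $\Bs$, but it is not a
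  vector space.
\end{enumerate}
\end{corollary}

The explosive interactions are built from an amplifier. A block of $\ell$ spins
in a suitable entangled state detects a rotation of its spins by an angle of
order $1/\ell$. In response, it rotates the spins of another block. We arrange
infinitely many layers of blocks so that a signal crosses all of them in finite
time. The repeated use of entangled blocks and controlled phases for fast
signalling is known from the time-dependent protocols of \cite{TGDLG} for
power-law pair interactions. To compare the true evolution with its mean-field
approximation, we adapt Pickl's counting method \cite{Pi}.

The paper is organized as follows. Section~\ref{s:gen} contains the proof of
Proposition~\ref{p:carleman} and a lemma which reduces the infinite system to a
finite one by freezing sites. In Section~\ref{s:cascade}, we introduce and
analyze the amplifier, which we call a cascade, and deduce
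Theorem~\ref{t:general}. In Section~\ref{s:ti}, we realize a cascade by a
translation invariant interaction and prove Theorem~\ref{t:main}.
Appendix~\ref{s:app} recalls the standard generation criterion and applies it to
the structure of $\Bsd$.

\smallskip
\noindent\textbf{Notation:} We fix two orthonormal vectors
$\ket0,\ket1\in\hf$, for an \emph{empty} and an \emph{occupied} site. The
projection $\proj1$ at the site $y$ is $\hat n_y$, and
$\hat N_Y:=\sum_{y\in Y}\hat n_y$. We write $\norm\Phi_{1/2}$ for $\norm\Phi_f$
with $f(n)=\sqrt n$. Note that every weight satisfies $f(n)\le kf(n')$ whenever
$n\le kn'$ and $k\ge1$.

\section{General results}\label{s:gen}
\subsection{Growth of oscillations}
Given $A\in\Aloc$ and $y\in\Gamma$, set
\[
  o_y(A):=\sup\{\norm{[A,U]}\mid U\in\Af_{\{y\}}\text{ unitary}\}.
\]
The vector $o(A):=(o_y(A))_{y\in\Gamma}$ has finite support. Let $E_y(A)$ be the
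Haar average of $UAU^*$ over the unitaries $U\in\Af_{\{y\}}$. The maps $E_y$ are
commuting contractions and $\norm{A-E_y(A)}\le o_y(A)$. Since
$(\prod_{y\in X}E_y)(A)$ commutes with $\Af_X$, we obtain
\begin{equation}\label{e:comm}
  \norm{[B,A]}\le2\norm B\sum_{y\in X}o_y(A),\quad\text{for all }B\in\Af_X.
\end{equation}
For a summable $\Phi$ and $N\ge1$, we introduce
\[
  H_{\Lambda,N}:=\sum_{X\subset\Lambda,\ |X|\le N}\Phi(X)
  \quad\text{and}\quad
  S_N(y,z):=4\sum_{X\ni y,z,\ |X|\le N}\norm{\Phi(X)}.
\]
The matrix $S_N$ is symmetric, has nonnegative entries, and its row sums are at
most $4m(N)$. Its norm on $\ell^1(\Gamma)$ is therefore at most $4m(N)$. The
next lemma is the usual Liggett or Lieb--Robinson estimate.

\begin{lemma}\label{l:osc}
Let $A\in\Aloc$ and
$A(t):=e^{\rmi tH_{\Lambda,N}}Ae^{-\rmi tH_{\Lambda,N}}$. For $t\ge0$, one has
$o(A(t))\le e^{tS_N}o(A)$ entrywise.
\end{lemma}
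\begin{proof}
Fix $y$ and a unitary $U\in\Af_{\{y\}}$. Write $H_{\Lambda,N}=H'+h$, where $h$
collects the terms with $X\ni y$. As $H'$ commutes with $U$, the commutator
$C(t):=[A(t),U]$ satisfies $C'=\rmi[H',C]+\rmi[[h,A(t)],U]$. The first term
generates isometries, so that
$\norm{C(t)}\le\norm{C(0)}+2\int_0^t\norm{[h,A(s)]}\,ds$. By \eqref{e:comm},
\[
  o_y(A(t))\le o_y(A)+\int_0^t\sum_zS_N(y,z)\,o_z(A(s))\,ds.
\]
Iterating this inequality gives the result.
\end{proof}

\subsection{A Carleman-type criterion for completeness}\label{s:carleman}
The idea is to raise the cut-off $N$ as time goes on, faster than the
oscillations can grow.

\begin{proof}[Proof of Proposition \ref{p:carleman}]
By Proposition~\ref{p:gen}, we have to show that $(1\pm\delta_\Phi)\Aloc$ is
dense. Since $-\Phi$ satisfies the same hypothesis, we treat only the minus
sign. Let $\omega$ be a linear functional on $\Af$ with $\norm\omega\le1$ and
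$\omega(\delta_\Phi(B))=\omega(B)$ for all $B\in\Aloc$. We fix $A\in\Aloc$ and
prove that $\omega(A)=0$.

Set $s_k:=1/(8m(4^k))$. As $m$ is nondecreasing, \eqref{e:carleman} gives
$\sum_ks_k=\infty$. Take integers $K'>K\ge1$ and a finite set $\Lambda$. Put
$t_K:=0$, $t_{k+1}:=t_k+s_k$, and $T:=t_{K'}$. For $t\in[t_k,t_{k+1})$, let
$N(t):=4^k$. We define continuous functions $A(t)\in\Aloc$ and
$w(t)\in\ell^1(\Gamma)$ on $[0,T]$ by
\[
  A'(t)=\rmi[H_{\Lambda,N(t)},A(t)],\quad A(0)=A,\qquad
  w'(t)=S_{N(t)}w(t),\quad w(0)=o(A).
\]
We have $\norm{A(t)}=\norm A$, and Lemma~\ref{l:osc} yields $o(A(t))\le w(t)$.
Note that $w$ does not depend on $\Lambda$. Since $e^{4m(4^k)s_k}\le2$,
\begin{equation}\label{e:w}
  \norm{w(t)}_1\le2^{k-K+1}\norm{o(A)}_1,\quad\text{for }t\in[t_k,t_{k+1}].
\end{equation}
By the choice of $\omega$, away from the points $t_k$,
\[
  \frac d{dt}\,e^{-t}\omega(A(t))
  =e^{-t}\omega\bigl(\rmi[H_{\Lambda,N(t)},A(t)]-\delta_\Phi(A(t))\bigr).
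\]
Only the sets $X$ with $|X|>N(t)$ or $X\not\subset\Lambda$ contribute to the
right-hand side. We have $\sum_{X\ni y,\,|X|>N}\norm{\Phi(X)}\le m(N)/N$. Hence,
by \eqref{e:comm},
\[
  |\omega(A)|\le e^{-T}\norm A+2\int_0^T\sum_yw_y(t)
  \Bigl(\frac{m(N(t))}{N(t)}
  +\sum_{X\ni y,\ X\not\subset\Lambda}\norm{\Phi(X)}\Bigr)dt.
\]
Let $\Lambda$ increase to $\Gamma$. The contribution of the last sum vanishes,
by dominated convergence. Using \eqref{e:w}, we are left with
\[
  |\omega(A)|\le e^{-T}\norm A
  +2\norm{o(A)}_1\sum_{k\ge K}2^{k-K+1}s_k\frac{m(4^k)}{4^k}
  =e^{-T}\norm A+4^{-K}\norm{o(A)}_1.
\]
We let first $K'\to\infty$, so that $T\to\infty$, and then $K\to\infty$.
\end{proof}

\subsection{Freezing all but finitely many sites}\label{s:freeze}
Let $V\subset\Gamma$ be finite. A \emph{background} is a family of unit vectors
$\zeta_y\in\hf$, indexed by $y\notin V$. We set
\[
  \Delta_y:=1-\proj{\zeta_y}\in\Af_{\{y\}}\quad\text{and}\quad
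  \Delta_X:=1-\prod_{y\in X\setminus V}(1-\Delta_y).
\]
Given a unit vector $\psi\in\hf^{\otimes V}$, we denote by $\omega_\psi$ the
state on $\Af$ which is the product of $\psi$ and of all the $\zeta_y$.

\begin{definition}\label{d:reduce}
We say that $\Phi$ \emph{reduces to} $H\in\Af_V$ in this background if there are
self-adjoint $h_X\in\Af_{X\cap V}$, all but finitely many of them zero, such
that $H=\sum_Xh_X$ and $\Phi(X)(1-\Delta_X)=h_X(1-\Delta_X)$ for all $X$.
\end{definition}

Taking adjoints, one sees that $\Phi(X)$ then commutes with $\Delta_X$. The
second point of the next lemma requires an argument, because $\Aloc$ is not
assumed to be a core.

\begin{lemma}\label{l:freeze}
Suppose that a summable $\Phi$ reduces to $H\in\Af_V$. Let $A\in\Af_V$, $t\ge0$,
and $\psi(t):=e^{-\rmi tH}\psi$.
\begin{enumerate}
\item If $\Lambda$ contains $V$ and all $X$ with $h_X\ne0$, then
  $\omega_\psi(\tau^t_\Lambda(A))=\langle\psi(t),A\psi(t)\rangle$.
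\item If $\norm\Phi_{1/2}<\infty$ and $\tau$ is a $C^*$-dynamics whose generator
  extends $\delta_\Phi$, then
  $\omega_\psi(\tau^t(A))=\langle\psi(t),A\psi(t)\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
With $\zeta:=\bigotimes_{y\in\Lambda\setminus V}\zeta_y$, we have
$H_\Lambda(\varphi\otimes\zeta)=(H\varphi)\otimes\zeta$ for all
$\varphi\in\hf^{\otimes V}$. This gives (1).

For (2), set $\omega_t:=\omega_\psi\circ\tau^t$ and
$p(t):=\sup_{y\notin V}\omega_t(\Delta_y)$. Take $y\in X\setminus V$. We have
$\Phi(X)\Delta_y=\Delta_X\Phi(X)\Delta_y$ and
$\Delta_X\le\sum_{z\in X\setminus V}\Delta_z$. The Cauchy--Schwarz inequality
gives
\[
  |\omega_t([\Phi(X),\Delta_y])|
  \le2\norm{\Phi(X)}\,\omega_t(\Delta_X)^{1/2}\omega_t(\Delta_y)^{1/2}
  \le2|X|^{1/2}\norm{\Phi(X)}\,p(t).
\]
Since $\frac d{dt}\omega_t(\Delta_y)=\omega_t(\delta_\Phi(\Delta_y))$ and
$p(0)=0$, we infer $p(t)\le2\norm\Phi_{1/2}\int_0^tp(s)\,ds$. Thus $p=0$, and
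$\omega_t(\Delta_X)=0$ for all $X$ and $t\ge0$. As $\Delta_X$ commutes with
$\Af_V$, it follows that $\omega_t([\Phi(X),A])=\omega_t([h_X,A])$. Summing over
$X$, we get $\frac d{dt}\omega_t(A)=\omega_t(\rmi[H,A])$ for all $A\in\Af_V$.
This linear equation in finite dimension determines $\omega_t$ on $\Af_V$.
\end{proof}

\section{The case of a cascade}\label{s:cascade}
\subsection{Blocks and cascades}
A \emph{block} is a nonempty, finite, linearly ordered set $B$ of sites. Let
$\ell:=|B|$. For $1\le j\le\ell$, let $\xi_j\in\hf^{\otimes B}$ be the vector in
which the first $j$ sites are occupied and the other ones are empty. For
$\theta\in\R$, set
\[
  \chi_B(\theta):=\frac1{\sqrt\ell}\sum_{j=1}^\ell e^{-\rmi j\theta}\xi_j
  =e^{-\rmi\theta\hat N_B}\chi_B(0).
\]
Then $|\langle\chi_B(\theta'),\chi_B(\theta)\rangle|^2
=\phi_\ell(\theta-\theta')$, where
$\phi_\ell(\theta):=\sin^2(\ell\theta/2)/(\ell^2\sin^2(\theta/2))\in[0,1]$ is
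the normalized Fej\'er kernel. We read the angle $\theta$ with the observable
\[
  W_B:=\phi_\ell(\pi/\ell)\sum_{j=1}^\ell\proj{\xi_j}-\proj{\chi_B(-\pi/\ell)}.
\]
It is self-adjoint, satisfies $\norm{W_B}\le1$, and annihilates the empty
configuration. Its expectation is
\[
  v_\ell(\theta):=\langle\chi_B(\theta),W_B\chi_B(\theta)\rangle
  =\phi_\ell(\pi/\ell)-\phi_\ell(\theta+\pi/\ell).
\]

\begin{lemma}\label{l:response}
One has $v_\ell(0)=0$. For $\ell\ge2$ and $\theta\in[0,1]$,
\[
  \tfrac1{40}\min(1,\ell\theta)\le v_\ell(\theta)\le1.
\]
\end{lemma}
\begin{proof}
Only the lower bound needs a proof. Let $\beta:=\pi/(2\ell)$. We have
$\phi_\ell(\pi/\ell)=(\ell\sin\beta)^{-2}\ge4/\pi^2$ and
$\phi_\ell(\theta+\pi/\ell)\le(\ell\sin(\beta+\theta/2))^{-2}$. The cosine
exceeds $1/4$ on $[0,\pi/4+1/2]$. Hence
$\sin(\beta+\theta/2)\ge\sin\beta+\theta/8\ge(1+u)\sin\beta$, with
$u:=\ell\theta/(4\pi)$. Therefore
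\[
  v_\ell(\theta)\ge\frac4{\pi^2}\Bigl(1-\frac1{(1+u)^2}\Bigr)
  \ge\frac4{\pi^2}\,\frac u{1+u}
  \ge\frac{4\min(1,\ell\theta)}{\pi^2(1+4\pi)}.
\]
It remains to note that $\pi^2(1+4\pi)<160$.
\end{proof}

\begin{definition}\label{d:cascade}
A \emph{cascade} consists of the following data.
\begin{itemize}
\item Pairwise disjoint nonempty finite sets $R_k\subset\Gamma$, $k\ge0$, called
  \emph{levels}. Each $R_k$ is partitioned into blocks of the same size
  $\ell_k$, with $\ell_k\ge2$ for $k\ge1$.
\item For every block $B$ of level $k\ge1$, a set $\pi(B)\subset R_{k-1}$ with
  $|\pi(B)|\le p_k$. We require that each $y\in R_{k-1}$ belongs to $\pi(B)$ for
  exactly $\nu_k\ge1$ blocks $B$ of level $k$.
\item Coupling constants $\gamma_k\in(0,1]$, $k\ge1$.
\end{itemize}
Set $\sigma_k:=\nu_k^{-1/2}+p_k/\nu_k$ and $\Pi_k:=\prod_{j<k}(3\ell_j)$. The
cascade is \emph{admissible} if
\begin{enumerate}
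\item[(C1)] $\gamma_k\to0$ and $\sum_k1/(\gamma_k\ell_k)<\infty$,
\item[(C2)] there are $\varepsilon_k\in(0,1/\ell_k]$, $k\ge1$, with
  $\varepsilon_k\le2\varepsilon_{k+1}$ for all $k$ and
  $\varepsilon_k=1/\ell_k$ for infinitely many $k$,
\item[(C3)] $\sum_k\Pi_k\sigma_k<\infty$.
\end{enumerate}
\end{definition}

Given $y\in R_{k-1}$, let $\overline W_y$ be the average of $W_B$ over the
$\nu_k$ blocks with $y\in\pi(B)$. On $V_K:=R_0\cup\dots\cup R_K$, we consider
the Hamiltonian
\begin{equation}\label{e:HK}
  H_K:=\sum_{k=1}^K\frac{\gamma_k}{\nu_k}
  \sum_{B\text{ of level }k}\hat N_{\pi(B)}W_B
  =\sum_{k=1}^K\gamma_k\sum_{y\in R_{k-1}}\hat n_y\overline W_y.
\end{equation}
In words, the blocks of level $k$ produce a field which rotates the spins of
level $k-1$. Condition (C3) makes the fluctuations of this field negligible, as
well as the reaction on level $k$. Conditions (C1) and (C2) say that doubling
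the angle at each level suffices to transmit a signal, and that the times needed
for the doublings are summable.

We use two initial vectors $\psi_{K,a}\in\hf^{\otimes V_K}$, with $a\in\{0,1\}$.
The vector $\psi_{K,a}$ is the tensor product of $\chi_B(a)$ over the blocks of
level $K$ and of $\chi_B(0)$ over all other blocks. We write
$\psi_{K,a}(t):=e^{-\rmi tH_K}\psi_{K,a}$.

\subsection{The mean-field approximation}
Fix $K$ and $a$. We define angles $\theta_k(t)$, for $t\ge0$, by $\theta_K:=a$
and
\begin{equation}\label{e:ode}
  \theta_{k-1}'=\gamma_kv_{\ell_k}(\theta_k),\qquad\theta_{k-1}(0)=0,
  \qquad\text{for }k=K,\dotsc,1.
\end{equation}

\begin{lemma}\label{l:meanfield}
For every block $B$ of level $k\in\{1,\dotsc,K\}$ and every $t\ge0$,
\[
  \bigl|\langle\psi_{K,a}(t),W_B\psi_{K,a}(t)\rangle
  -v_{\ell_k}(\theta_k(t))\bigr|\le6e^t\sum_{j\ge k}\Pi_j\sigma_j.
\]
\end{lemma}
\begin{proof}
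We abbreviate $\psi:=\psi_{K,a}(t)$ and $\bar v_k:=v_{\ell_k}(\theta_k(t))$. For
a block $B$ of level $k$, let $P_B:=\proj{\chi_B(\theta_k(t))}$ and
$Q_B:=1-P_B$. Let $e_k(t)$ be the maximum of $\norm{Q_B\psi}$ over these blocks.
Note that $e_k(0)=0$. Since $P_BW_BP_B=\bar v_kP_B$, we have
\begin{equation}\label{e:split}
  W_B-\bar v_k=(W_B-\bar v_k)Q_B+Y_B,\quad\text{where }Y_B:=Q_BW_BP_B.
\end{equation}
Here $\norm{W_B-\bar v_k}\le2$, $\norm{Y_B}\le1$, and
$\norm{Y_B^*\psi}\le e_k$. Consequently,
\begin{equation}\label{e:expect}
  |\langle\psi,W_B\psi\rangle-\bar v_k|\le3e_k.
\end{equation}
Distinct blocks $B,B'$ of level $k$ are disjoint, whence
$|\langle Y_B\psi,Y_{B'}\psi\rangle|
=|\langle Y_{B'}^*\psi,Y_B^*\psi\rangle|\le e_k^2$. The average of $Y_B\psi$
over $\nu_k$ distinct blocks thus has norm at most $(e_k^2+1/\nu_k)^{1/2}$. By
\eqref{e:split},
\begin{equation}\label{e:fluct}
  \norm{(\overline W_y-\bar v_k)\psi}\le3e_k+\nu_k^{-1/2},
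  \quad\text{for all }y\in R_{k-1}.
\end{equation}

Next we estimate $e_k$. From $Q_B'=-\rmi\theta_k'[\hat N_B,Q_B]$, we get
\[
  (Q_B\psi)'=-\rmi H_KQ_B\psi+\rmi[H_K-\theta_k'\hat N_B,Q_B]\psi.
\]
The first term on the right preserves the norm. For $1\le k<K$, \eqref{e:HK} and
\eqref{e:ode} give
\[
  [H_K-\theta_k'\hat N_B,Q_B]
  =\gamma_{k+1}\sum_{y\in B}[\hat n_y,Q_B](\overline W_y-\bar v_{k+1})
  +\frac{\gamma_k}{\nu_k}\hat N_{\pi(B)}[W_B,Q_B].
\]
For $k=K$, only the last term is present. The commutator of a contraction with
an orthogonal projection has norm at most $1$. Using \eqref{e:fluct}, we obtain
$e_K(t)\le t\sigma_K$ and
\[
  e_k(t)\le\int_0^t
  \bigl(3\ell_ke_{k+1}(s)+\ell_k\sigma_{k+1}+\sigma_k\bigr)\,ds,
  \quad\text{for }1\le k<K.
\]
By iteration, and since $\Pi_j\ell_j\le\Pi_{j+1}$,
\[
  e_k(t)\le\sum_{j=k}^K\frac{t^{j-k+1}}{(j-k+1)!}\,
  \Pi_j(\sigma_j+\ell_j\sigma_{j+1})\le2e^t\sum_{j\ge k}\Pi_j\sigma_j.
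\]
We conclude with \eqref{e:expect}.
\end{proof}

\subsection{A signal coming from infinity}
We show that the value of $a$ can be read at a fixed level, however large $K$
is.

\begin{lemma}\label{l:signal}
Consider an admissible cascade. For every $t>0$, there is a block $B$, of some
level $k\ge1$, such that for all $K>k$,
\[
  \langle\psi_{K,1}(t),W_B\psi_{K,1}(t)\rangle
  -\langle\psi_{K,0}(t),W_B\psi_{K,0}(t)\rangle\ge\frac1{80}.
\]
\end{lemma}
\begin{proof}
Set $s_j:=80/(\gamma_j\ell_j)$. By (C1)--(C3), there is $k\ge1$ with
$\varepsilon_k=1/\ell_k$ and
\[
  \sum_{j>k}s_j\le t,\qquad\sup_{j>k}\gamma_jt\le1,\qquad
  6e^t\sum_{j\ge k}\Pi_j\sigma_j\le\frac1{160}.
\]
Let $B$ be a block of level $k$ and let $K>k$. For $a=0$, all the angles vanish
identically, so that $v_{\ell_k}(\theta_k(t))=0$.

Take now $a=1$. By Lemma~\ref{l:response} and downward induction on $j$, the
functions $\theta_K,\dotsc,\theta_k$ are nondecreasing on $[0,t]$ and take their
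values in $[0,1]$ there. We claim that
\[
  \theta_j(s_{j+1}+\dots+s_K)\ge\varepsilon_j,\quad\text{for }k\le j\le K.
\]
This is clear for $j=K$, where the sum is empty. Suppose that it holds for some
$j>k$. From the time $s_{j+1}+\dots+s_K$ until the time $t$,
Lemma~\ref{l:response} gives
$\theta_{j-1}'\ge\gamma_j\ell_j\varepsilon_j/40$. During a further time $s_j$,
the angle $\theta_{j-1}$ thus increases by at least
$2\varepsilon_j\ge\varepsilon_{j-1}$. This proves the claim. In particular,
$\theta_k(t)\in[1/\ell_k,1]$ and $v_{\ell_k}(\theta_k(t))\ge1/40$. By
Lemma~\ref{l:meanfield}, the difference in the statement is at least
$1/40-2/160=1/80$.
\end{proof}

Here is the tool which produces all our examples.

\begin{proposition}\label{p:explosive}
Let $\Phi$ be an interaction with $\norm\Phi_{1/2}<\infty$. Suppose there is an
admissible cascade such that, for every $K\ge1$, $\Phi$ reduces to
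$H_K\in\Af_{V_K}$ in some background. Then $\Phi$ is explosive.
\end{proposition}
\begin{proof}
Let $\omega_{K,a}$ be the state on $\Af$ given by $\psi_{K,a}$ and by the
background chosen for $K$. The states $\omega_{K,0}$ and $\omega_{K,1}$ agree on
$\Af_X$ when $X\cap R_K=\emptyset$. As the levels are disjoint and $\Aloc$ is
dense,
\begin{equation}\label{e:weak}
  \lim_{K\to\infty}\bigl(\omega_{K,1}(C)-\omega_{K,0}(C)\bigr)=0,
  \quad\text{for all }C\in\Af.
\end{equation}
Fix $t>0$ and take $B$ and $k$ as in Lemma~\ref{l:signal}. If (E1) fails because
of a dynamics $\tau$, let $C:=\tau^t(W_B)$. If $\tau^t_{\Lambda_n}(W_B)$
converges along some exhaustion, let $C$ be the limit. In both cases $C\in\Af$,
and Lemma~\ref{l:freeze} shows that
$\omega_{K,a}(C)=\langle\psi_{K,a}(t),W_B\psi_{K,a}(t)\rangle$ for all $K>k$.
Then Lemma~\ref{l:signal} contradicts \eqref{e:weak}.
\end{proof}

\subsection{The possible weights}\label{s:general}
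Without translation invariance, a cascade can be written down directly.

\begin{proof}[Proof of Theorem \ref{t:general}]
The two monotonicity properties of a weight give
$\min(n,N)\le Nf(n)/f(N)$ for all $n$ and $N$. Hence
$m(N)\le\norm\Phi_fN/f(N)$, and (1) follows from
Proposition~\ref{p:carleman}.

We prove (2). Replacing $f(n)$ by $f(n)+\sqrt n$, we may assume that
$f(n)\ge\sqrt n$. Set $\ell_k:=2^k$, $\varepsilon_k:=2^{-k}$, and
$\gamma_k:=1/f(2^k)$. Condition (C2) is clear. Condition (C1) holds because
$\sum_kf(2^k)/2^k<\infty$, by Cauchy condensation. Let $R_0$ be a single site.
Given $R_0,\dotsc,R_{k-1}$, set $p_k:=|R_{k-1}|$ and choose $\nu_k\ge p_k$ so
large that $\Pi_k\sigma_k\le2^{-k}$. Let $R_k$ be a union of $\nu_k$ disjoint
blocks, each made of $2^k$ sites not used before, and put $\pi(B):=R_{k-1}$ for
each of them. This cascade is admissible. We define
\[
  \Phi(\{y\}\cup B):=\frac{\gamma_k}{\nu_k}\,\hat n_yW_B,
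  \quad\text{for $y\in R_{k-1}$, $B$ of level $k$, and $k\ge1$,}
\]
and $\Phi(X):=0$ for all other $X$. For $x\in R_k$,
\[
  \sum_{X\ni x}f(|X|)\norm{\Phi(X)}
  \le\gamma_{k+1}f(2^{k+1}+1)+\gamma_k\frac{p_k}{\nu_k}f(2^k+1)\le4,
\]
where the second term is absent if $k=0$. Thus
$\norm\Phi_{1/2}\le\norm\Phi_f\le4$. Since $W_B$ annihilates the empty
configuration, $\Phi$ reduces to $H_K$ in the background where all sites outside
$V_K$ are empty. Proposition~\ref{p:explosive} applies.
\end{proof}

\section{Translation invariant interactions}\label{s:ti}
Throughout this section, $\Gamma=\Z^d$.

\subsection{Completeness}
Translation invariance removes the supremum from the definition of $m(N)$. This
is the source of the gain over Theorem~\ref{t:general}.

\begin{proof}[Proof of Theorem \ref{t:main} (1)]
Let $\Phi\in\Bc_f\setminus\{0\}$ be such that $\sum_N1/(Nm(N))<\infty$. By
Proposition~\ref{p:carleman}, it is enough to deduce that
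$\sum_r\kappa_f(2^r)<\infty$. Set
\[
  J_n:=\sum_{X\ni0,\ |X|=n}\norm{\Phi(X)}\quad\text{and}\quad
  T_j:=\sum_{n\ge j}J_n,
\]
so that $m(N)=\sum_{j\le N}T_j$ and $\norm\Phi_f=\sum_nf(n)J_n$. The function
$m$ is unbounded. For $s>0$, let $N(s)$ be the least $N\ge1$ with $m(N)\ge s$,
and put $n_r:=N(2^r)$. On the one hand,
\begin{equation}\label{e:first}
  \sum_{r\ge1}\frac{\log n_r}{2^r}
  \le\sum_{r\ge1}\frac1{2^r}\sum_{N:\ m(N)<2^r}\frac1N
  \le\sum_{N\ge1}\frac2{N\,m(N)}<\infty.
\end{equation}
On the other hand, $u(j):=f(j^2)/j^2$ is nonincreasing. By distinguishing
$j^2\le n$ from $j^2>n$, we see that $u(j)\le f(n)(j^{-2}+n^{-1})$ for all $j$
and $n$. Hence $\sum_{j\le n}u(j)\le3f(n)$. Moreover, $N(s)=j$ on an interval of
length $T_j$. It follows that
\begin{equation}\label{e:second}
  \sum_{r\ge1}2^{r-1}u(n_r)\le\int_0^\infty u(N(s))\,ds
  =\sum_jT_ju(j)=\sum_nJ_n\sum_{j\le n}u(j)\le3\norm\Phi_f.
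\end{equation}
Testing the infimum which defines $\kappa_f(2^r)$ with $n=n_r^2$, and using
\eqref{e:first} and \eqref{e:second}, we obtain $\sum_r\kappa_f(2^r)<\infty$.
\end{proof}

\subsection{A cascade inside the integers}\label{s:embed}
From now on, we assume that $\sum_r\kappa_f(2^r)<\infty$. We group the levels of
the cascade into \emph{stages} $r=1,2,\dotsc$ All the levels of one stage will
be driven by translates of the same finitely many terms.

Choose $n_r$ which attains the infimum $\kappa_f(2^r)$ up to an error $2^{-r}$,
and set
\[
  L_r:=\max(n_r,16^r),\qquad c_r:=\frac{2^r}{L_r},\qquad
  D_r:=\lceil\log_2L_{r+1}\rceil.
\]
Since $f(L_r)/L_r\le f(n_r)/n_r$ and $\log L_r\le\log n_r+r\log16$, we have
\begin{equation}\label{e:param}
  \sum_rc_rf(L_r)<\infty,\qquad\sum_rc_r\sqrt{L_r}<\infty,\qquad
  \sum_r\frac{D_r}{2^r}<\infty.
\end{equation}
Let $k_1:=0$ and $k_{r+1}:=k_r+D_r$. Stage $r$ consists of the levels
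$k=k_r+\rho$ with $1\le\rho\le D_r$. For these we put $\ell_k:=L_r$, and we put
$\ell_0:=1$. This fixes the numbers $\Pi_k$. Then we choose integers
$M_r\ge2D_r$ so large that
\begin{equation}\label{e:M}
  D_r\,\Pi_{k_{r+1}}\Bigl(\sqrt{2/M_r}+2D_r/M_r\Bigr)\le2^{-r}.
\end{equation}

We identify $\Z$ with the first coordinate axis of $\Z^d$. For each stage $r$,
we pick positive integers, called the \emph{generators} of this stage,
\[
  u_r,\qquad b_r,\qquad
  g_{r,\mu,j}\quad(1\le\mu\le M_r,\ 1\le j\le L_r).
\]
We enumerate all generators and let them grow so rapidly that the following
holds: a finite integer combination of generators, in which those of stage $r$
have coefficients of modulus at most $4L_r$ for every $r$, vanishes only if all
its coefficients vanish. Every relation considered below satisfies this bound.
We may therefore compare coefficients freely.

Let $I_r:=\{iu_r\mid0\le i<L_r\}$. Let $G_{r,\rho}$ be the set of all sums
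$g_{r,\mu_1,j_1}+\dots+g_{r,\mu_\rho,j_\rho}$ in which $\mu_1,\dotsc,\mu_\rho$
are pairwise distinct. Starting from $R_0:=\{0\}$, we define, for $k=k_r+\rho$
in stage $r$,
\[
  Z_k:=R_{k_r}+G_{r,\rho},\qquad R_k:=Z_k+I_r,\qquad F_k:=Z_k+b_r.
\]
The blocks of level $k$ are the sets $z+I_r$, $z\in Z_k$, with the order of
$\Z$. The points of $F_k$ are the \emph{flags} of level $k$. We record the
following facts.
\begin{enumerate}
\item[(P1)] In a point of $R_k\cup F_k$, each generator $g_{r,\mu,j}$ has
  coefficient $0$ or $1$, and exactly $k$ of them occur.
\item[(P2)] The generator $b_r$ has coefficient $1$ in the flags of stage $r$,
  and coefficient $0$ in all other flags and in all levels. In $Z_k$ and $F_k$,
  with $k$ in stage $r$, the coefficient of $u_r$ is $0$.
\item[(P3)] If $u_r$ occurs in a point of $R_k\cup F_k$, then so does some
  $g_{r,\mu,j}$.
\end{enumerate}
In particular, all the blocks and all the sets $F_k$ are pairwise disjoint. For
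a block $B$ of level $k=k_r+\rho$, we set
\[
  \pi(B):=(B-G_{r,1})\cap R_{k-1}.
\]

\begin{lemma}\label{l:admissible}
These data form an admissible cascade, with
\[
  p_k=D_rL_r,\qquad\nu_k=(M_r-\rho+1)L_r,\qquad
  \gamma_k:=\frac{c_r\nu_k}{M_rL_r}.
\]
Every $y\in\pi(B)$ has exactly one representation $y=x-g$ with $x\in B$ and
$g\in G_{r,1}$.
\end{lemma}
\begin{proof}
Let $B=z+I_r$ and $y=x-g\in\pi(B)$. The coefficient of $u_r$ in $y$ determines
$x$, and hence $g$. By (P1), $g$ is one of the $\rho$ elements of $G_{r,1}$
which occur in $z$. Thus $|\pi(B)|\le\rho L_r\le p_k$. Conversely, let
$y\in R_{k-1}$. Exactly $\rho-1$ indices $\mu$ of stage $r$ are used in $y$, and
$y+g_{r,\mu,j}$ lies in $R_k$ if and only if $\mu$ is not one of them. Different
generators lead to different blocks. This gives the value of $\nu_k$.

As $M_r\ge2D_r$, we have $c_r/2\le\gamma_k\le c_r\le8^{-r}$. Therefore
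$\gamma_k\to0$ and $\sum_k1/(\gamma_k\ell_k)\le\sum_r2D_r/2^r<\infty$, by
\eqref{e:param}. This is (C1). For (C2), take $\varepsilon_k:=2^{1-\rho}/L_r$.
It equals $1/\ell_k$ at the first level of each stage, and
$\varepsilon_k=2\varepsilon_{k+1}$ inside a stage. At the last level of a stage,
$\varepsilon_k\le2^{1-D_r}\le2/L_{r+1}=2\varepsilon_{k+1}$. Finally,
$\sigma_k\le\sqrt{2/M_r}+2D_r/M_r$, and (C3) follows from \eqref{e:M}.
\end{proof}

\subsection{The explosive interaction}
For $r\ge1$ and $1\le\mu\le M_r$, consider the set of $4L_r-1$ sites
\[
  X_{r,\mu}:=\{-g_{r,\mu,j}\mid1\le j\le L_r\}\cup(I_r-I_r)\cup(b_r-I_r).
\]
For $0\le i<L_r$, let
\[
  P_{r,i}:=\hat n_{b_r-iu_r}
  \prod_{0\le i'<L_r,\ i'\ne i}\bigl(1-\hat n_{b_r-i'u_r}\bigr).
\]
For fixed $r$, these projections are mutually orthogonal. We define
\begin{equation}\label{e:Phi}
  \Phi(X_{r,\mu}):=\frac{c_r}{M_rL_r}
  \Bigl(1-\prod_{j=1}^{L_r}\bigl(1-\hat n_{-g_{r,\mu,j}}\bigr)\Bigr)
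  \sum_{i=0}^{L_r-1}P_{r,i}\,W_{I_r-iu_r}.
\end{equation}
The first part of $X_{r,\mu}$ looks for a spin to rotate. The third part looks
for a flag, whose position tells which block is to be read in the second part.
The three parts are disjoint, so that $\Phi(X_{r,\mu})$ is self-adjoint and has
norm at most $c_r/(M_rL_r)$.

No two of the sets $X_{r,\mu}$ are translates of each other, because
$b_r+g_{r,\mu,1}$ is a difference of two points of $X_{r,\mu}$ and of no other
set of the family. We may thus extend \eqref{e:Phi} by translation invariance,
and set $\Phi(X):=0$ for all remaining $X$. Exactly $|X_{r,\mu}|$ translates of
$X_{r,\mu}$ contain the origin. Hence
\begin{equation}\label{e:norm}
  \norm\Phi_f\le\sum_rM_r\cdot4L_r\cdot4f(L_r)\cdot\frac{c_r}{M_rL_r}
  =16\sum_rc_rf(L_r)<\infty,
\end{equation}
by \eqref{e:param}. The same computation with the weight $\sqrt n$ gives
$\norm\Phi_{1/2}<\infty$.

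\begin{lemma}\label{l:reduce}
Let $K\ge1$. Consider the background outside $V_K$ in which the sites of
$F_1\cup\dots\cup F_K$ are occupied and all other sites are empty. In this
background, $\Phi$ reduces to $H_K$.
\end{lemma}
\begin{proof}
Set $\Sigma:=V_K\cup F_1\cup\dots\cup F_K$. Take $X=X_{r,\mu}+x$, with
$x\in\Z^d$. We compute $\Phi(X)$ on the range of $1-\Delta_X$. On this subspace,
$\hat n_y=0$ for $y\in X\setminus\Sigma$. By \eqref{e:Phi}, $\Phi(X)$ vanishes
there unless, for some $i$ and $j$,
\[
  y_1:=x+b_r-iu_r\in\Sigma\quad\text{and}\quad y_2:=x-g_{r,\mu,j}\in\Sigma.
\]
In that case, the coefficient of $b_r$ in $y_1-y_2=b_r-iu_r+g_{r,\mu,j}$ is $1$.
By (P2), $y_1=z+b_r$ with $z\in Z_k$, for some level $k=k_r+\rho\le K$ of stage
$r$. Thus $x=z+iu_r$ lies in the block $B:=z+I_r$.

Conversely, let $x=z+iu_r$ be any point of such a block. The third part of $X$
consists of the sites $z+b_r+(i-i')u_r$, with $0\le i'<L_r$. By (P2), only the
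one with $i'=i$ lies in $\Sigma$, and it is an occupied flag. Therefore the
translate of the last sum in \eqref{e:Phi} acts as $W_{I_r-iu_r+x}=W_B$.

We look at the first part of $X$. By (P1), $x-g_{r,\mu,j}$ can belong to
$\Sigma$ only if $g_{r,\mu,j}$ occurs in $z$. For given $\mu$, this happens for
at most one $j$. Suppose that it does, and write $g:=g_{r,\mu,j}$. If
$\rho\ge2$, then $x-g\in R_{k-1}$. If $\rho=1$, then $x-g\in R_{k-1}+iu_r$. This
point lies in $R_{k-1}$ if $i=0$, and outside $\Sigma$ if $i\ne0$, by (P3).

We have shown that $\Phi(X)(1-\Delta_X)=h_X(1-\Delta_X)$, where
\[
  h_X=\frac{c_r}{M_rL_r}\,\hat n_{x-g_{r,\mu,j}}W_B
\]
if $x$ lies in a block $B$ of a level $k\le K$ of stage $r$ and
$x-g_{r,\mu,j}\in R_{k-1}$ for some, necessarily unique, $j$. In all other
cases, $h_X=0$. We sum over $x\in B$ and over $\mu$. By the last assertion of
Lemma~\ref{l:admissible}, the result is
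$(\gamma_k/\nu_k)\hat N_{\pi(B)}W_B$. Summing over the blocks gives
\eqref{e:HK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} (2)]
By \eqref{e:norm}, $\Phi\in\Bc_f$. We have also seen that
$\norm\Phi_{1/2}<\infty$. In view of Lemmas~\ref{l:admissible} and
\ref{l:reduce}, Proposition~\ref{p:explosive} shows that $\Phi$ is explosive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
For $f(n)=n^\alpha$, the choice $n=\lceil\lambda^{2/(1-\alpha)}\rceil$ gives
$\kappa_f(\lambda)=O(\lambda^{-1}\log\lambda)$ as $\lambda\to\infty$. So (1)
follows from Theorem~\ref{t:main}.

For $f$ as in (2), we claim that $\kappa_f(\lambda)\asymp(\log\lambda)^{-p/2}$
for large $\lambda$. For the upper bound, take
$\log n\asymp\lambda(\log\lambda)^{-p/2}$. For the lower bound, note that
$\lambda^{-1}\log n+\lambda f(n)/n$ is at least $1$ if $\log n\ge\lambda$, and
also if $n$ stays in a bounded set and $\lambda$ is large. For the other $n$, it
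is at least
\[
  2\Bigl(\frac{f(n)\log n}n\Bigr)^{1/2}\asymp(\log\log n)^{-p/2}
  \ge(\log\lambda)^{-p/2}.
\]
Hence $\sum_r\kappa_f(2^r)$ diverges if and only if $p\le2$. The series
$\sum_nf(n)/n^2$ diverges if and only if $p\le1$. Now apply
Theorems~\ref{t:main} and \ref{t:general}.

Point (3) follows from (1) and Proposition~\ref{p:baire}.
\end{proof}

We close with a word on the scope of the examples.

\begin{remark}
The diameters of the sets $X_{r,\mu}$ are enormous compared with their
cardinalities, and our results do not identify the optimal decay in the
diameter. Also, the states $\omega_{K,a}$ which witness the explosion are not
translation invariant. Nothing is claimed against the existence of a weaker time
evolution in the representation associated with an equilibrium state.
\end{remark}

\appendix
\section{Generators and generic interactions}\label{s:app}
The following criterion is classical, see \cite[Theorem 3.2.50]{BR1} and
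\cite[Proposition 6.2.3]{BR2}. We include the short argument.

\begin{proposition}\label{p:gen}
Let $\Phi$ be summable. Then $\delta_\Phi$ is closable, and $\Phi$ is complete
if and only if $(1+\delta_\Phi)\Aloc$ and $(1-\delta_\Phi)\Aloc$ are dense in
$\Af$. In this case, the dynamics is the strong limit of $\tau^t_\Lambda$ along
any exhaustion, locally uniformly in $t$.
\end{proposition}
\begin{proof}
The derivation $\delta_\Lambda:=\rmi[H_\Lambda,\cdot\,]$ generates a group of
isometries. Hence $\norm{(1-\lambda\delta_\Lambda)A}\ge\norm A$ for all
$\lambda\in\R$. Since $\delta_\Lambda(A)\to\delta_\Phi(A)$ for $A\in\Aloc$, both
$\delta_\Phi$ and $-\delta_\Phi$ are dissipative, and in particular closable. By
the Lumer--Phillips theorem \cite[Section II.3]{EN}, the closure generates a
strongly continuous group of isometries if and only if the two ranges are dense.
The Trotter--Kato theorem \cite[Section III.4]{EN} then gives the convergence of
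$\tau_\Lambda^t$. As a strong limit of $*$-automorphisms, the group consists of
$*$-homomorphisms, and these are invertible.
\end{proof}

As an application, explosion is exceptional in the sense of Baire.

\begin{proposition}\label{p:baire}
The set $\Bsd$ is a dense $G_\delta$ subset of $\Bs$. Every element of $\Bs$ is
the sum of two elements of $\Bsd$.
\end{proposition}
\begin{proof}
Let $(A_j)_j$ be a dense sequence in $\Af$. For fixed $B\in\Aloc$, the map
$\Phi\mapsto\delta_\Phi(B)$ is continuous on $\Bs$. Therefore the sets
\[
  \bigl\{\Phi\in\Bs\mid\norm{A_j-(1\pm\delta_\Phi)B}<1/n
  \text{ for some }B\in\Aloc\bigr\}
\]
are open. By Proposition~\ref{p:gen}, $\Bsd$ is their intersection over $j$,
$n$, and the two signs. It is dense, since it contains the interactions of
finite range, for which $m$ is bounded. Given $\Phi\in\Bs$, Baire's theorem
shows that $\Bsd$ meets $\Phi-\Bsd$.
\end{proof}

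\begin{thebibliography}{TGDLG}
\bibitem[AM]{AM} H.~Araki and H.~Moriya, \emph{Equilibrium statistical mechanics
of fermion lattice systems}, Rev. Math. Phys. 15 (2003), 93--198.

\bibitem[Be]{Be} Ju.~M.~Berezanskii, \emph{Expansions in eigenfunctions of
selfadjoint operators}, Amer. Math. Soc., 1968.

\bibitem[BDPP]{BDPP} L.~Bertini, A.~De Sole, G.~Posta, and C.~Presilla,
\emph{Perturbative criteria for the ergodicity of interacting dissipative
quantum lattice systems}, arXiv:2402.15488.

\bibitem[BR1]{BR1} O.~Bratteli and D.~W.~Robinson, \emph{Operator algebras and
quantum statistical mechanics 1}, 2nd ed., Springer, 1987.

\bibitem[BR2]{BR2} O.~Bratteli and D.~W.~Robinson, \emph{Operator algebras and
quantum statistical mechanics 2}, 2nd ed., Springer, 1997.

\bibitem[BP]{BP} J.-B.~Bru and W.~de Siqueira Pedra, \emph{Lieb--Robinson bounds
for multi-commutators and applications to response theory}, Springer, 2017.

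\bibitem[EN]{EN} K.-J.~Engel and R.~Nagel, \emph{One-parameter semigroups for
linear evolution equations}, Springer, 2000.

\bibitem[Ha]{Ha} T.~E.~Harris, \emph{The theory of branching processes},
Springer, 1963.

\bibitem[Is]{Is} R.~B.~Israel, \emph{Convexity in the theory of lattice gases},
Princeton Univ. Press, 1979.

\bibitem[JPS1]{JPS1} V.~Jak\v si\'c, C.-A.~Pillet, and A.~Szczepanek,
\emph{Approach to equilibrium in translation-invariant quantum systems:
structural results II}, arXiv:2610.21475.

\bibitem[JPS2]{JPS2} V.~Jak\v si\'c, C.-A.~Pillet, and A.~Szczepanek,
\emph{Dynamical conservation laws in quantum spin systems}, arXiv:2610.21489.

\bibitem[LR]{LR} E.~H.~Lieb and D.~W.~Robinson, \emph{The finite group velocity
of quantum spin systems}, Comm. Math. Phys. 28 (1972), 251--257.

\bibitem[Li]{Li} T.~M.~Liggett, \emph{Interacting particle systems}, Springer,
1985.

\bibitem[Ma]{Ma} T.~Matsui, \emph{Markov semigroups on UHF algebras}, Rev. Math.
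Phys. 5 (1993), 587--600.

\bibitem[NOS]{NOS} B.~Nachtergaele, Y.~Ogata, and R.~Sims, \emph{Propagation of
correlations in quantum lattice systems}, J. Stat. Phys. 124 (2006), 1--13.

\bibitem[NSY]{NSY} B.~Nachtergaele, R.~Sims, and A.~Young, \emph{Quasi-locality
bounds for quantum lattice systems. I}, J. Math. Phys. 60 (2019), 061101.

\bibitem[Pi]{Pi} P.~Pickl, \emph{A simple derivation of mean field limits for
quantum systems}, Lett. Math. Phys. 97 (2011), 151--164.

\bibitem[Ro]{Ro} D.~W.~Robinson, \emph{Statistical mechanics of quantum spin
systems. II}, Comm. Math. Phys. 7 (1968), 337--348.

\bibitem[RWW]{RWW} C.~Rubiliani, M.~Wesle, and T.~Wessel, \emph{Lieb--Robinson
bounds for irreversible dynamics via adaptive Dyson expansion},
arXiv:2610.12731.

\bibitem[Ru]{Ru} D.~Ruelle, \emph{Statistical mechanics: rigorous results},
Benjamin, 1969.

\bibitem[Si]{Si} B.~Simon, \emph{The statistical mechanics of lattice gases,
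Vol.~I}, Princeton Univ. Press, 1993.

\bibitem[Sz]{Sz} A.~Szczepanek, \emph{On the regularity of transported
interactions in quantum lattice spin systems}, arXiv:2612.44656.

\bibitem[TWW]{TWW} S.~Teufel, M.~Wesle, and T.~Wessel, \emph{Dynamics generated
by spatially growing derivations on quasi-local algebras}, arXiv:2511.02941.

\bibitem[TGDLG]{TGDLG} M.~C.~Tran, A.~Y.~Guo, A.~Deshpande, A.~Lucas, and
A.~V.~Gorshkov, \emph{Optimal state transfer and entanglement generation in
power-law interacting systems}, Phys. Rev. X 11 (2021), 031016.
\end{thebibliography}

\end{document}
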